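# Rigged Configurations and Affine Kostka–Foulkes Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a positive combinatorial formula for the Kostka–Foulkes polynomials of $\widehat{\mathfrak{sl}}_N$, for every $N$ and every positive level. They are the cocharge generating functions of explicit sets of rigged configurations on a cyclic quiver. The formula comes from a theorem valid for every quiver without loops. That theorem extends Lusztig's fermionic formula for the graded multiplicities in the homology of quiver varieties beyond type ADE.

## 1 Introduction

Many polynomials of representation theory are defined by alternating sums and yet have nonnegative coefficients. The Bethe ansatz sometimes explains what these coefficients count. The Kostka–Foulkes polynomials of $\mathfrak{sl}_N$ are the basic example: Kirillov and Reshetikhin [KR] wrote them as sums over rigged configurations. Lusztig [Lu] conjectured that the analogous sums of type ADE, the fermionic forms of [HKOTY], are the graded multiplicities in the homology of Nakajima's quiver varieties. This is now a theorem [KN].

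Both problems make sense for Kac–Moody algebras, where much less is known.

- Viswanath [Vi] studied Kostka–Foulkes polynomials in this generality and computed them at level one in simply laced affine types. Slofstra [Sl] proved their positivity in affine types by a cohomological argument. To our knowledge, no positive combinatorial formula has been given at higher levels, even for $\widehat{\mathfrak{sl}}_2$.
- Mozgovoy [Mo] related a signed fermionic form to the quiver varieties of an arbitrary quiver. Outside type ADE, the positive fermionic form does not give the graded multiplicities (Example 4.4).

This paper solves the first problem in affine type A and the second for every quiver without loops. The main formula is

$$K_{\lambda\mu}(q)=\sum_{R}q^{\mathrm{cc}(R)} .$$

Here $\lambda,\mu$ are dominant weights of $\widehat{\mathfrak{sl}}_N$ of level $k$. The sum runs over highest weight rigged configurations on the cyclic quiver with $k$ vertices that avoid two patterns of riggings (Theorem 4.3).

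The method comes from Sakamoto [Sa]. Using the convexity of the vacancy numbers, he proved in types A and D that the box removal step of the rigged configuration bijection commutes with the Kashiwara operators. For a general quiver there is no tensor product of finite crystals to receive such a bijection. However, one can still remove boxes, one at a time and without bounding the riggings. We prove three things about this process.

- Its end point does not depend on the order of the removals.
- All its fibres are isomorphic.
- The fibre over the empty configuration is stable under the Kashiwara operators.

This fibre gives a crystal for the whole homology of the quiver varieties. Its highest weight elements count the graded multiplicities (Theorem 4.1).

Section 2 recalls the two families of polynomials. Section 3 defines rigged configurations and the operators on them. Section 4 states the theorems and reduces them to three propositions, which are proved in Sections 5, 6 and 7. Section 8 discusses earlier work.

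## 2 Background on quiver varieties and Kostka–Foulkes polynomials

### 2.1 Quiver varieties

Let $Q$ be a finite quiver without loops, with vertex set $I$ and symmetric Cartan matrix $C$. Let $\mathfrak g$ be its Kac–Moody algebra. We write $L(\Lambda)$ for the irreducible module of highest weight $\Lambda$, and $B(\Lambda)$ for its crystal. For $v\in\mathbb Z^I$ and $w\in\mathbb Z_{\ge0}^I$ put
$$\alpha(v)=\sum_a v_a\alpha_a,\qquad z^v=e^{-\alpha(v)},\qquad \Lambda_w=\sum_a w_a\Lambda_a .$$

For a partition $\xi$, let $\ell(\xi)$ be its length and $m_j(\xi)$ the number of its parts equal to $j$. Put
$$b_\xi(t)=\prod_j\prod_{i=1}^{m_j(\xi)}(1-t^i),\qquad \langle\xi,\xi'\rangle=\sum_{i,j}\min(\xi_i,\xi'_j),$$
where $\xi'$ denotes a second partition. For a tuple of partitions $\nu=(\nu^{(a)})_{a\in I}$, put $|\nu|=(|\nu^{(a)}|)_a$ and $\mathrm{cc}(\nu)=\frac12\sum_{a,b}C_{ab}\langle\nu^{(a)},\nu^{(b)}\rangle$. Define

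$$r(w)=\sum_\nu z^{|\nu|}\,q^{-\mathrm{cc}(\nu)}\prod_a\frac{q^{w_a\ell(\nu^{(a)})}}{b_{\nu^{(a)}}(q^{-1})}. \tag{2.1}$$

Let $\mathfrak M(v,w)$ be Nakajima's quiver variety, of complex dimension $2D(v,w)$. Hausel's formula [Ha, Theorem 1] is
$$\sum_{v,i}\dim H^{2i}(\mathfrak M(v,w))\,q^{D(v,w)-i}z^v=\frac{r(w)}{r(0)} .$$
Up to the factor $e^{\Lambda_w}$, this is the graded character of Nakajima's representation of $\mathfrak g$ on the homology [Na1]. The *graded multiplicities* $\mathsf m(v,w)$ are defined by

$$e^{\Lambda_w}\frac{r(w)}{r(0)}=\sum_v \mathsf m(v,w)\,\mathrm{ch}\,L(\Lambda_w-\alpha(v)). \tag{2.2}$$

The sum is over those $v\ge0$ for which $\Lambda_w-\alpha(v)$ is dominant. We set $\mathsf m(v,w)=0$ for all other $v$.

### 2.2 Kostka–Foulkes polynomials

Let $N\ge2$. Denote the simple roots of $\widehat{\mathfrak{sl}}_N$ by $\beta_i$ $(i\in\mathbb Z/N)$, its null root by $\delta$, and its Weyl group by $W$. For dominant integral weights $\lambda,\mu$ whose difference lies in the root lattice, put

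$$K_{\lambda\mu}(q)=\sum_{\tau\in W}\mathrm{sgn}(\tau)\,\wp\big(\tau(\lambda+\rho)-\mu-\rho\big),\qquad \sum_\beta\wp(\beta)e^{-\beta}=\prod_{\beta>0}(1-qe^{-\beta})^{-\mathrm{mult}\,\beta}.$$

The root $n\delta$ has multiplicity $N-1$. Define $\widetilde\wp$ and $\widetilde K_{\lambda\mu}$ in the same way, with this multiplicity replaced by $N$. Since $W$ fixes $\delta$,

$$\sum_{j\in\mathbb Z}\widetilde K_{\lambda+j\delta,\mu}\,\zeta^j=\prod_{n\ge1}\frac1{1-q\zeta^n}\ \sum_{j\in\mathbb Z}K_{\lambda+j\delta,\mu}\,\zeta^j. \tag{2.3}$$

## 3 Rigged configurations and the Kashiwara operators

### 3.1 Definition of the rigged configurations

A *rigged configuration* $R$ assigns to each $a\in I$ a finite multiset of *$a$-strings* $(\ell,x)$. Here $\ell\ge1$ is the *length* and $x\in\mathbb Z$ is the *rigging*. No bounds are imposed on $x$.

The lengths form partitions $\nu^{(a)}$. Write $m^{(a)}_j=m_j(\nu^{(a)})$ and $|R|=|\nu|$. The *vacancy numbers* and the *cocharge* are
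$$p^{(a)}_j=-\sum_bC_{ab}\sum_i\min(j,\nu^{(b)}_i),\qquad \mathrm{cc}(R)=\mathrm{cc}(\nu)+(\text{sum of all riggings}).$$

The *corigging* of an $a$-string $(\ell,x)$ is $y=p^{(a)}_\ell-x$. Let $R^*$ be obtained from $R$ by exchanging riggings and coriggings. The vacancy numbers of all the strings add up to $-2\,\mathrm{cc}(\nu)$, so $\mathrm{cc}(R^*)=-\mathrm{cc}(R)$. Put
$$\varepsilon_a(R)=-\min\big(\{0\}\cup\{\text{riggings of $a$-strings}\}\big),\qquad \eta_a(R)=\varepsilon_a(R^*).$$

Let $\mathcal R(w)$ be the set of $R$ with $\eta_a(R)\le w_a$ for all $a$. Summing over the coriggings $y\ge-w_a$ gives

$$r(w)=\sum_{R\in\mathcal R(w)}q^{\mathrm{cc}(R)}z^{|R|}, \tag{3.1}$$

where the coefficients are expanded as Laurent series in $q^{-1}$.

Let $\mathrm{RC}(w)$ be the set of $R\in\mathcal R(w)$ with $\varepsilon_a(R)=0$ for all $a$. Let $\mathrm{RC}(v,w)$ be its subset defined by $|R|=v$. These are the usual highest weight rigged configurations: every $a$-string $(\ell,x)$ satisfies
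$$0\le x\le P^{(a)}_\ell:=w_a+p^{(a)}_\ell .$$
The *fermionic form* is $M(v,w)=\sum_{R\in\mathrm{RC}(v,w)}q^{\mathrm{cc}(R)}$.

### 3.2 Convexity of the vacancy numbers

Fix $R$, a vertex $a$ and an integer $\kappa\ge\eta_a(R)$. Define
$$G(0)=\varepsilon_a(R),\qquad G(j)=\varepsilon_a(R)+\kappa+p^{(a)}_j\quad(j\ge1).$$
For large $j$, $G(j)$ equals
$$\varphi_{a,\kappa}(R):=\varepsilon_a(R)+\kappa-(C|R|)_a .$$
Put $n_j=-\sum_{b\ne a}C_{ab}m^{(b)}_j\ge0$. This number vanishes exactly when no neighbour of $a$ has a string of length $j$. For $j\ge1$ we have

$$G(j-1)-2G(j)+G(j+1)=2m^{(a)}_j-n_j-\kappa\,\delta_{j1}. \tag{3.2}$$

Call $j$ *occupied* if $j=0$ or $m^{(a)}_j>0$.

**Lemma 3.1.** *We have $G\ge0$, and hence $\varphi_{a,\kappa}(R)\ge0$. Suppose that $G(j)=0$ at an unoccupied $j$. Then $G$ vanishes on the closed interval from the preceding occupied value to the next one, or to $\infty$ if there is no next one.*

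*Proof.* If $(\ell,x)$ is an $a$-string with corigging $y$, then $G(\ell)=(x+\varepsilon_a)+(y+\kappa)\ge0$. By (3.2), $G$ is concave between consecutive occupied values. After the last one it is concave and eventually constant, hence nondecreasing. So $G\ge0$. A nonnegative concave function with an interior zero vanishes identically. ∎

In particular, for $R\in\mathrm{RC}(w)$ we have $P^{(a)}_j\ge0$ for all $a$ and all $j\ge1$, and $\Lambda_w-\alpha(|R|)$ is dominant.

### 3.3 The operators

Let $n\ge1$. Each of the following operators changes one string and keeps the coriggings of all other strings fixed.

- If $\varepsilon_a(R)=n$, then $e_a$ replaces a shortest $a$-string of the form $(\ell,-n)$ by $(\ell-1,1-n)$. If $\ell=1$, the string is deleted.
- If $\varepsilon_a(R)<n$, then $f_{a,n}$ replaces a longest $a$-string of the form $(\ell,1-n)$ by $(\ell+1,-n)$. If there is none, it creates the string $(1,-n)$, and we take $\ell=0$.

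Thus $f_{a,n}$ adds $-C_{ab}$ to the rigging of every other $b$-string longer than $\ell$. The usual Kashiwara operator is $f_aR=f_{a,\varepsilon_a(R)+1}R$.

**Lemma 3.2.** *The map $e_a$ is a bijection from $\{\varepsilon_a=n\}$ to $\{\varepsilon_a<n\}$, with inverse $f_{a,n}$. Moreover*

$$\mathrm{cc}(f_{a,n}R)=\begin{cases}\mathrm{cc}(R)&\text{if }\varepsilon_a(R)=n-1,\\ \mathrm{cc}(R)-(n-1)&\text{if }\varepsilon_a(R)<n-1.\end{cases} \tag{3.3}$$

*Proof.* After $e_a$ acts on $(\ell,-n)$, the other $a$-strings of length at least $\ell$ have riggings at least $2-n$. The shorter ones have riggings at least $1-n$. So $\varepsilon_a<n$, and $f_{a,n}$ undoes the step.

After $f_{a,n}$ produces $(\ell+1,-n)$, the other $a$-strings longer than $\ell$ have riggings at least $-n$. The remaining ones have riggings at least $1-n$. So $\varepsilon_a=n$, and $e_a$ undoes the step.

The new box raises $\mathrm{cc}(\nu)$ by $1+\sum C_{ab}$, where the sum is over the other strings longer than $\ell$ and $b$ is the vertex of the string. The riggings of those strings fall by $\sum C_{ab}$ in total. The selected string contributes $-1$ if it already existed and $-n$ if it is new. For $n\ge2$ it is new exactly when $\varepsilon_a(R)<n-1$. ∎

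The *box removal* $d_a$ and its inverses are the mirror images of these operators:
$$d_aR=(e_aR^*)^*,\qquad g_{a,n}R=(f_{a,n}R^*)^* .$$
So $d_a$ is defined when some $a$-string has a negative corigging. It shortens a shortest $a$-string of minimal corigging, raises that corigging by one, and keeps all other riggings fixed.

**Definition 3.3.** A rigged configuration is *terminal* if no $d_a$ applies to it, that is, if it lies in $\mathcal R(0)$. It is *contractible* if some sequence of operators $d_a$ takes it to $\varnothing$. We write $\mathcal C$ for the set of contractible rigged configurations.

We use two known results.

**(S)** [Sch, Theorem 3.7]. Let $Q$ be of type ADE and $R\in\mathrm{RC}(v,w)$. The graph generated from $R$ by the $f_a$ inside $\mathcal R(w)$ is the crystal $B(\Lambda_w-\alpha(v))$. We need only type $A_2$.

**(SS)** [SS1]. For every $Q$, the set generated from $\varnothing$ by the $f_a$ is the crystal $B(\infty)$.

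## 4 The fermionic formulas

### 4.1 Statement of the main results

**Theorem 4.1.** *For every quiver without loops,*
$$\mathsf m(v,w)=\sum_{R\in\mathrm{RC}(v,w)\cap\,\mathcal C}q^{\mathrm{cc}(R)} .$$

By Proposition 4.7 below, contractibility can be tested by removing boxes in any order. This takes at most $\sum_av_a$ steps.

For affine quivers the test can be replaced by a forbidden pattern. Let $\delta=(\delta_a)$ be the null root of $Q$. A *block* of length $n$ consists of $\delta_a$ strings $(n,0)$ at each vertex $a$.

**Corollary 4.2.** *If $Q$ is of affine type, then $\mathsf m(v,w)=\sum q^{\mathrm{cc}(R)}$, summed over the $R\in\mathrm{RC}(v,w)$ that contain no block.*

Now let $\lambda$ and $\mu$ be dominant weights of $\widehat{\mathfrak{sl}}_N$ of level $k\ge2$, with $\lambda-\mu=\sum_iu_i\beta_i$ and $u_i\in\mathbb Z$. Extend $u_i$ and $\beta_i$ periodically to $i\in\mathbb Z$. Choose integers $\mu_i$ $(i\in\mathbb Z)$ with $\mu_{i+1}-\mu_i=\langle\mu,\beta_i^\vee\rangle$, and put $\lambda_i=\mu_i+u_{i-1}-u_i$. Then $\lambda_{i+1}-\lambda_i=\langle\lambda,\beta_i^\vee\rangle$. Both sequences are weakly increasing, and they grow by $k$ when $i$ grows by $N$.

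Write $t_+=\max(t,0)$. For $a\in\mathbb Z$ define

$$w_a=\#\{i\in\mathbb Z:\mu_i=a\},\qquad v_a=u_i+\sum_{j\le i}(\lambda_j-a)_++\sum_{j>i}(a-\lambda_j)_+ , \tag{4.1}$$

where $i$ is any index with $\mu_i\le a\le\mu_{i+1}$. The choice does not matter: if $\mu_i=a$, the values for $i$ and $i-1$ differ by $u_i-u_{i-1}+\lambda_i-a=0$.

Both $v$ and $w$ are $k$-periodic. We regard them as vectors for the cyclic quiver with vertices $0,1,\dots,k-1$, which has a double edge when $k=2$. We have $\sum_aw_a=N$.

Let $R\in\mathrm{RC}(w)$ and $n\ge1$. Put $J_n=\{a:P^{(a)}_n>0\}$. This set is nonempty, because $\sum_aP^{(a)}_n=N$. Let $o_a$ be the number of $a$-strings equal to $(n,0)$. We call $R$ *$n$-primitive* if both of the following hold.

1. Some $a\in J_n$ has $o_a=0$. Let $c$ be the smallest such $a$.
2. At least one of these three statements is false:
   - there is a $c$-string $(n,1)$;
   - $o_a\ge2$ for all $a\in J_n$ with $a<c$;
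   - $o_a\ge1$ for all $a\in J_n$ with $a>c$.

We call $R$ *primitive* if it is $n$-primitive for every $n$.

**Theorem 4.3.** *With $v$ and $w$ as in (4.1),*
$$K_{\lambda\mu}(q)=\sum_{R\in\mathrm{RC}(v,w)\ \mathrm{primitive}}q^{\mathrm{cc}(R)} .$$

**Example 4.4.** Let $Q$ have vertices $0,1$ joined by $r\ge2$ edges. Take $w=(1,0)$ and $v=(1,1)$. An element of $\mathrm{RC}(v,w)$ has riggings $0\le x_0\le r-1$ and $0\le x_1\le r-2$, and cocharge $2-r+x_0+x_1$. So $M(v,w)$ contains negative powers of $q$ when $r\ge3$.

The element is contractible exactly when $x_0=r-1$. Hence $\mathsf m(v,w)=q+\dots+q^{r-1}$. This agrees with $\mathfrak M(v,w)=T^*\mathbb P^{r-1}$, whose top homology belongs to $L(\Lambda_w)$.

**Example 4.5.** Let $N=k=2$, $\mu=\Lambda_0+\Lambda_1$ and $\lambda=\mu+2\delta$. Then $w=(1,1)$ and $v=(2,2)$. The possible $\nu$ are $((2),(2))$ and $((1,1),(1,1))$. Both have $\mathrm{cc}(\nu)=0$ and all $P^{(a)}_n=1$.

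The primitive riggings are $(0;1)$ and $(1;1)$ for the first, and $(0,1;1,1)$ and $(1,1;1,1)$ for the second. So $K_{\lambda\mu}=q+q^2+q^3+q^4$. The alternating sum gives the same value, in the form $(q+3q^2+q^3+q^4)-2q^2$.

**Remark 4.6.** The rule also holds for $k=1$, with one vertex and $C=0$. There, primitivity says that all riggings lie in $\{2,\dots,N\}$. The generating function is $\prod_{n\ge1}\prod_{i=2}^N(1-q^i\zeta^n)^{-1}$, which is the level one formula of [Vi].

### 4.2 Statements to be proved

**Proposition 4.7.**

1. *Apply operators $d_a$ to $R$ for as long as possible. The terminal result $\pi(R)$ does not depend on the choices made.*
2. *For every terminal $T$ there is a bijection $\psi_T:\pi^{-1}(T)\to\pi^{-1}(\varnothing)=\mathcal C$ that preserves all $\eta_a$ and commutes with all $d_a$.*

**Proposition 4.8.**

1. *Under the operators $f_a$, the set $\mathcal C\cap\mathcal R(w)$ is the disjoint union of crystals $B(\Lambda_w-\alpha(|R|))$ with highest weight elements $R\in\mathcal C\cap\mathrm{RC}(w)$.*
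2. *Let $R$ be any rigged configuration with $\eta_b(R)<n$. Then $\varepsilon_a(g_{b,n}R)=\varepsilon_a(R)+1$ if $a=b$ and $\varphi_{a,n-1}(R)=0$. Otherwise $\varepsilon_a(g_{b,n}R)=\varepsilon_a(R)$.*

**Proposition 4.9.** *With $v$ and $w$ as in (4.1), we have $\mathsf m(v,w)=\widetilde K_{\lambda\mu}(q)$.*

### 4.3 Deduction of the main results

*Proof of Theorem 4.1.* Let $T=\pi(R)$ and $R'=\psi_T(R)$. By the mirror image of (3.3), the change of cocharge under $d_a$ depends only on the values of $\eta_a$ before and after the step. Hence
$$\mathrm{cc}(R)=\mathrm{cc}(R')+\mathrm{cc}(T),\qquad |R|=|R'|+|T| .$$
By Proposition 4.7, $R\mapsto(R',T)$ is a bijection from $\mathcal R(w)$ to $(\mathcal C\cap\mathcal R(w))\times\mathcal R(0)$. So (3.1) gives
$$\frac{r(w)}{r(0)}=\sum_{R\in\mathcal C\cap\mathcal R(w)}q^{\mathrm{cc}(R)}z^{|R|}.$$
The operators $f_a$ preserve cocharge, by (3.3). Now apply Proposition 4.8(1) and compare with (2.2). ∎

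*Proof of Corollary 4.2.* We first determine $\mathrm{RC}(0)$. Let $T\in\mathrm{RC}(0)$, and let $c_j\in\mathbb Z^I$ list the heights of the $j$th columns of its partitions. The vacancy numbers of its strings are nonnegative and add up to $-\sum_jc_j^{\mathsf T}Cc_j$. Since $C$ is positive semidefinite with radical spanned by $\delta$, every $c_j$ is a multiple of $\delta$. Hence all vacancy numbers and riggings vanish. So $\mathrm{RC}(0)$ consists of the unions of blocks, and these satisfy $\mathrm{cc}(T)=0$ and $C|T|=0$.

By Proposition 4.8(2), box removal never increases any $\varepsilon_a$. So $\pi$ maps $\mathrm{RC}(w)$ into $\mathrm{RC}(0)$. For $T\in\mathrm{RC}(0)$, the same statement, the equation $C|T|=0$ and induction show that $\psi_T$ preserves every $\varepsilon_a$. Therefore

$$\sum_vM(v,w)z^v=\prod_{n\ge1}\frac1{1-z^{n\delta}}\ \sum_v\mathsf m(v,w)z^v. \tag{4.2}$$

Adding or deleting a block changes neither the vacancy numbers nor the cocharge. It preserves $\mathrm{RC}(w)$, because all $P^{(a)}_n\ge0$. So (4.2) also holds with $\mathsf m$ replaced by the sum over the configurations without blocks. ∎

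*Proof of Theorem 4.3.* Replacing $\lambda$ by $\lambda+\delta$ adds $1$ to every $v_a$. So (4.2), Proposition 4.9 and (2.3) give

$$\sum_jM(v+j\delta,w)\,\zeta^j=\prod_{n\ge1}\frac1{(1-\zeta^n)(1-q\zeta^n)}\ \sum_jK_{\lambda+j\delta,\mu}(q)\,\zeta^j . \tag{4.3}$$

It remains to remove the product bijectively. Fix $R\in\mathrm{RC}(w)$ and $n\ge1$.

If $a\notin J_n$, then $P^{(a)}_n=0$. By Lemma 3.1 and (3.2), this implies $2m^{(a)}_n\ge m^{(a-1)}_n+m^{(a+1)}_n$. If the minimum of $a\mapsto m_n^{(a)}$ is attained at such a vertex, it is therefore attained at both neighbours. Hence it is attained in $J_n$. Outside $J_n$, every string of length $n$ has rigging $0$. We conclude:

(†) If every vertex in $J_n$ has a string of length $n$, then every other vertex has a string $(n,0)$.

Let $Z_n$ add a string $(n,0)$ at every vertex. By (†), its image consists exactly of the $R$ that violate condition 1.

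On the $R$ that satisfy condition 1, let $Z'_n$ add $(n,1)$ at the vertex $c$ and $(n,0)$ at every other vertex. The result lies in $\mathrm{RC}(w)$, since $P^{(c)}_n\ge1$. It satisfies condition 1 with the same $c$. By (†), the image of $Z_n'$ consists exactly of the $R$ that satisfy condition 1 and violate condition 2.

Thus every $R$ is uniquely of the form $Z_n^i(Z_n')^jR_0$ with $R_0$ being $n$-primitive. Both operators preserve all vacancy numbers, so different values of $n$ do not interact. Both add $n\delta$ to the size, and they add $0$ and $1$ respectively to the cocharge. So (4.3) also holds with $K$ replaced by the sum over primitive configurations. ∎

## 5 Proof of Proposition 4.7

### 5.1 Outline

We conjugate by $*$ and work with $e_a$ and $f_{a,n}$. Call $T$ a *sink* if all $\varepsilon_a(T)$ vanish. We must prove the following.

**(U)** Every $R$ leads to a unique sink. The sets of elements leading to any two sinks are in bijection, by a map that preserves all $\varepsilon_a$ and commutes with all $e_a$.

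In this section $\pi(R)$ denotes the sink of $R$. By Lemma 3.2, a bijection as in (U) also commutes with all $f_{a,n}$.

For one vertex, Lemma 3.2 identifies each fibre of $\pi$ with the set of finite strictly increasing sequences of positive integers. So (U) holds for one vertex, and hence for two nonadjacent vertices. We next treat type $A_2$, then quivers without multiple edges, and finally all quivers.

### 5.2 Type $A_2$

For $\theta\in\mathbb Z_{\ge0}^2$, let $H_\theta$ be the set of $R$ with $\varepsilon_1(R)\le\theta_1$ and $\varepsilon_2(R)\le\theta_2$. Let $\omega_1,\omega_2$ be the unit vectors. Adding $\theta_c$ to all riggings at each vertex $c$ turns $f_{c,\theta_c+n}$ into $f_{c,n}$. So it suffices to prove the next two lemmas for $\theta=0$.

**Lemma 5.1.** *Let $\{a,b\}=\{1,2\}$. The following map is a bijection from $\{0,1,2\}\times H_\theta$ to $H_{\theta+\omega_a}$:*
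$$(0,T)\mapsto T,\qquad(1,T)\mapsto f_{a,\theta_a+1}T,\qquad(2,T)\mapsto f_{a,\theta_a+1}f_{b,\theta_b+1}T .$$

*Proof.* Let $T\in H_0$. Since $f_a$ never lowers a $b$-rigging, we have $f_aT\in H_{\omega_a}$.

Suppose that $f_b$ adds its box to $T$ in column $j$. In $f_bT$, the $a$-strings of length at least $j$ have positive riggings. The only negative $b$-riggings equal $-1$ and occur at lengths at least $j$. So $f_a$ next adds a box in a column $i\le j$, and this removes all negative $b$-riggings. Hence $f_af_bT\in H_{\omega_a}$.

Conversely, let $\varepsilon_a(R)=1$ and $\varepsilon_b(R)=0$. Suppose that $e_a$ removes a box from column $i$. In $e_aR$, all $a$-riggings are nonnegative, and those at lengths at least $i$ are positive. The only negative $b$-riggings equal $-1$ and occur at lengths at least $i$. If there are none, then $e_aR\in H_0$. Otherwise $e_b$ removes a box from a column $j\ge i$, and $e_be_aR\in H_0$.

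The three cases are distinguished by $\varepsilon_a(R)$ and $\varepsilon_b(e_aR)$. So injectivity follows from Lemma 3.2. ∎

Applying Lemma 5.1 twice gives two bijections $H_{\theta+\omega_1+\omega_2}\to\{0,1,2\}^2\times H_\theta$, according to which coordinate is lowered first.

**Lemma 5.2.** *These two bijections have the same $H_\theta$-component. Their words in $\{0,1,2\}^2$ correspond under a fixed permutation.*

*Proof.* Let $T\in H_0$. Choose $w$ so large that $T\in\mathrm{RC}(w)$ and both coordinates of its weight are at least $4$. By (S), $T$ satisfies the standard identities for a highest weight element of an $A_2$-crystal:
$$f_1f_2f_1T=f_2f_1^2T,\qquad f_1f_2^2T=f_2f_1f_2T,\qquad f_1f_2^2f_1T=f_2f_1^2f_2T .$$
We also have $f_{1,1}f_{2,2}T=f_{2,1}f_{1,2}T$. Indeed, both sides lower every rigging of $T$ by $1$ and add a string $(1,-1)$ at each vertex. The nine elements over $T$ are therefore as follows.

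| element | word, $\theta_1$ lowered first | word, $\theta_2$ lowered first |
|---|---|---|
| $T$ | 00 | 00 |
| $f_2T$ | 01 | 10 |
| $f_2f_1T$ | 02 | 11 |
| $f_1T$ | 10 | 01 |
| $f_1f_2T$ | 11 | 02 |
| $f_1f_2f_1T=f_2f_1^2T$ | 12 | 21 |
| $f_{1,1}f_{2,2}T=f_{2,1}f_{1,2}T$ | 20 | 20 |
| $f_1f_2^2T=f_2f_1f_2T$ | 21 | 12 |
| $f_1f_2^2f_1T=f_2f_1^2f_2T$ | 22 | 22 |

The table does not depend on $T$. ∎

A monotone lattice path from $\theta$ to $0$ now gives a bijection $H_\theta\to\{0,1,2\}^{\theta_1+\theta_2}\times H_0$. Let $\pi(R)$ be the second component, and write $R\sim R'$ if $R$ and $R'$ have the same word.

By Lemma 5.2, neither $\pi$ nor $\sim$ depends on the path. Neither depends on $\theta$, since enlarging $\theta$ only prefixes zeros to the word. Each equivalence class meets each fibre of $\pi$ exactly once. Membership of $H_\theta$ can be read from the word along a path through $\theta$, so equivalent elements have the same $\varepsilon_1$ and $\varepsilon_2$.

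Finally, suppose that $(\varepsilon_1(R),\varepsilon_2(R))=\theta+\omega_a$. In Lemma 5.1, $R$ corresponds to $(1,S)$ or $(2,S)$ for some $S\in H_\theta$. Then $e_aR\in H_{\theta+\omega_b}$ corresponds to $(0,S)$ or $(1,S)$ respectively. So $e_a$ preserves $\pi$ and respects $\sim$. This proves (U) in type $A_2$.

### 5.3 Quivers without multiple edges

Fix $a\ne b$. Record the $a$-strings and $b$-strings by their riggings, and all other strings by their coriggings. Then $e_a$ and $e_b$ act on the first part as they do for the subquiver on $\{a,b\}$, and they fix the second part. So (U) holds for the pair $e_a,e_b$. Let $\pi_{ab}$ be its sink map.

If $e_aR$ and $e_bR$ are both defined, they both lead to $\pi_{ab}(R)$. Induction on the number of boxes shows that the sink of $R$ is unique.

Let $T,T'$ be sinks. We construct $\psi:\pi^{-1}(T)\to\pi^{-1}(T')$ by induction on the number of boxes, starting with $\psi(T)=T'$. Assume that $\psi$ preserves all $\varepsilon_c$ and commutes with all $e_c$ on elements with fewer boxes than $R$. If $\varepsilon_a(R)=n>0$, put $\psi_a(R)=f_{a,n}\psi(e_aR)$.

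Let $b\ne a$ and $S=\pi_{ab}(R)$. Then $\varepsilon_a$ and $\varepsilon_b$ vanish on $\psi(S)$. Let $\chi:\pi_{ab}^{-1}(S)\to\pi_{ab}^{-1}(\psi S)$ be the bijection for the pair $a,b$. Both $\chi$ and $\psi$ commute with the operators $f_{a,\bullet}$ and $f_{b,\bullet}$. So they agree on the elements of $\pi_{ab}^{-1}(S)$ with fewer boxes than $R$, and hence $\chi(R)=\psi_a(R)$.

It follows that $\varepsilon_b(\psi_aR)=\varepsilon_b(R)$. If this number is positive, then also $\psi_b(R)=\chi(R)=\psi_a(R)$. So $\psi(R):=\psi_a(R)$ is well defined and has the required properties. Exchanging $T$ and $T'$ gives the inverse map.

### 5.4 The general case

Order $I$, and choose $n_0\ge\max|C_{ab}|$. Define a quiver $\widehat Q$ on $I\times\mathbb Z/n_0$ by joining $(a,i)$ to $(b,i+j)$ whenever $a<b$ and $0\le j<-C_{ab}$. It has no multiple edges. For $b\neq a$, each vertex over $a$ has $-C_{ab}$ neighbours over $b$.

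Lift $R$ by copying its $a$-strings to every vertex over $a$. Then $e_a$ and $f_{a,n}$ lift to the products over $i$ of the commuting operators $e_{(a,i)}$ and $f_{(a,i),n}$. Sinks lift to sinks, so the sink of $R$ is unique.

The bijection of (U) for $\widehat Q$ commutes with all $f_{(a,i),n}$. It therefore sends the lift of $f_{a_1,n_1}\cdots f_{a_r,n_r}T$ to the lift of $f_{a_1,n_1}\cdots f_{a_r,n_r}T'$. This proves (U) for $Q$. ∎

## 6 Proof of Proposition 4.8

### 6.1 The commutation relations

If $a\ne b$, then $f_a$ commutes with $g_{b,n}$. Indeed, $f_a$ fixes the coriggings at $b$ and $g_{b,n}$ fixes the riggings at $a$, so neither operator affects the choice made by the other. For the same reason, $f_a$ preserves $\eta_b$ and $g_{b,n}$ preserves $\varepsilon_a$.

For $a=b$ we use convexity.

**Lemma 6.1.** *Let $\kappa\ge\eta_a(R)$. Put $\varphi=\varphi_{a,\kappa}(R)$, $f=f_a$ and $g=g_{a,\kappa+1}$.*

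1. *If $\varphi=0$, then $fR=gR$.*
2. *If $\varphi\ge1$, then $\eta_a(fR)\le\kappa$ and $\varepsilon_a(gR)=\varepsilon_a(R)$.*
3. *If $\varphi\ge2$, then $fgR=gfR$.*

*Proof.* We use the notation of Section 3.2. Label each $a$-string by $\bar x=x+\varepsilon_a(R)$ and $\bar y=y+\kappa$. These labels are nonnegative, and $\bar x+\bar y=G(\ell)$. Adjoin infinitely many strings of length $0$ with $\bar x=\varepsilon_a(R)$ and $\bar y=0$.

The operator $g$ lengthens a longest string with $\bar y=0$ and gives it $\bar y=-1$. Let $i$ be the old length of this string. The operator $f$ does the same with $\bar x$ in place of $\bar y$, at a length $j$. Lengthening a string of length $\ell$ lowers $G$ by $2$ at all arguments greater than $\ell$.

(1) Let $r$ be the largest occupied value. As $G$ is nonnegative and nondecreasing on $[r,\infty)$, it vanishes there. So $i=j=r$. By (3.2), $n_\ell=0$ for $\ell>r$. Both operators produce a string of length $r+1$ with $\bar x=\bar y=-1$, and neither changes any other label.

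(2) We have $G\ge1$ at all occupied values greater than $i$, and at infinity. By Lemma 3.1, $G(i+1)\ge1$. Likewise $G(j+1)\ge1$. The string lengthened by $f$ gets $\bar y=G(j+1)-1\ge0$, so $\eta_a(fR)\le\kappa$.

The string lengthened by $g$ gets $\bar x=G(i+1)-1\ge0$. So $\varepsilon_a$ is unchanged, except possibly when $\varepsilon_a(R)>0$ and this string was the only one with $\bar x=0$.

In that case $i\ge1$, $G(i)=0$, $m_i^{(a)}=1$, and $G\ge1$ at all other occupied values. Lemma 3.1 gives $G(i-1)\ge1$, and (3.2) then gives $G(i+1)\le1$. So the lengthened string still has $\bar x=0$.

(3) By (2), both composites are defined, and the labels $\bar x,\bar y$ also govern the second step. We begin with two observations.

(a) *Suppose that in both orders $g$ lengthens one string and $f$ lengthens a different one, at the lengths $i$ and $j$. Then the results agree.* The first string ends with $\bar y=-1$ and the second with $\bar x=-1$. Every other rigging is changed only by $f$, by an amount determined by $j$.

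(b) *If $i\ge j$ and $G(i+1)=1$, then $i=j$, $G(i)=0$, $G(i+2)=2$ and $m^{(a)}_{i+1}=n_{i+1}=0$.* Indeed, $G\ge2$ at all occupied values greater than $i$, and at infinity. So $i+1$ is unoccupied, and concavity forces $G(i+2)\ge2$. Now (3.2) gives $G(i)=0$, $G(i+2)=2$ and $n_{i+1}=0$. The strings of length $i$ then have $\bar x=0$, so $j=i$. The same statement holds with $i$ and $j$ exchanged.

**Case A: $i\ne j$ or $G(i)>0$.** The two operators select different strings of $R$. The choice of $f$ can change after $g$ only if $i\ge j$ and $G(i+1)=1$. This is excluded by (b). By symmetry, the choice of $g$ does not change after $f$. So (a) applies.

**Case B: $i=j$, $G(i)=0$ and $G(i+1)=1$.** In either order the same string is lengthened twice. By (b), it ends with length $i+2$ and $\bar x=\bar y=-1$. There are no other strings of length $i+1$ at $a$ or at its neighbours. So the remaining riggings agree.

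**Case C: $i=j$, $G(i)=0$ and $G(i+1)\ge2$.** The second operator does not select the string lengthened by the first. If there is another string of length $i$, it selects that one, and (a) applies.

Otherwise $i\ge1$ and $m^{(a)}_i=1$. Then (3.2) gives $G(i-1)=0$, $G(i+1)=2$ and $n_i=0$. Let $r$ be the largest occupied value below $i$. By Lemma 3.1, $G=0$ on $[r,i]$. Hence $n_\ell=0$ for $r<\ell\le i$.

In either order, strings of lengths $i$ and $r$ are lengthened. The new value of $G$ is $-2$ at both new lengths, so both strings end with $\bar x=\bar y=-1$. No other string at $a$ or at its neighbours has length in $(r,i]$. So the remaining riggings agree. ∎

Parts (1) and (2) of the lemma, with the remark on $a\ne b$, prove Proposition 4.8(2).

### 6.2 Stability of the contractible configurations

Suppose that $R=g_{a,n}S$. If $\varphi_{a,n-1}(S)\le1$, then Proposition 4.8(2) gives $\varphi_{a,n}(R)=0$. So Lemma 6.1 yields

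$$f_aR=\begin{cases}g_{a,n}f_aS&\text{if }\varphi_{a,n-1}(S)\ge2,\\ g_{a,n+1}R&\text{otherwise.}\end{cases} \tag{6.1}$$

In particular, $f_a$ never decreases $\eta_a$.

**Lemma 6.2.** *Let $R\in\mathcal C$. Then $f_aR\in\mathcal C$. If $\varepsilon_a(R)>0$, then $R\in f_a\mathcal C$.*

*Proof.* The set $\mathcal C$ is generated from $\varnothing$ by the $g_{b,n}$, and $f_a\varnothing=g_{a,1}\varnothing$. The first claim follows by induction from (6.1) and the commutation for $b\neq a$.

For the second claim, write $R=g_{b,n}S$ with $S\in\mathcal C$. If $b=a$ and $\varphi_{a,n-1}(S)=0$, then $R=f_aS$.

Otherwise $\varepsilon_a(S)=\varepsilon_a(R)>0$. By induction, $S=f_aS'$ with $S'\in\mathcal C$. We have $\eta_b(S')\le\eta_b(S)<n$. If $b=a$, we also have $\varphi_{a,n-1}(S')=\varphi_{a,n-1}(S)+1\ge2$. In either case $R=g_{b,n}f_aS'=f_ag_{b,n}S'$. ∎

*Proof of Proposition 4.8(1).* By Lemma 6.2, $\mathcal C$ is the union of the sets generated by the $f_a$ from the sinks $R_0\in\mathcal C$. By (U), these sets are disjoint, and each is isomorphic to the set generated from $\varnothing$. By (SS), each is a copy of $B(\infty)$.

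No $f_a$ decreases any $\eta_b$. So if $f_aR\in\mathcal R(w)$, then $R\in\mathcal R(w)$. In particular, the copy generated by $R_0$ meets $\mathcal R(w)$ only if $R_0\in\mathrm{RC}(w)$.

For $R\in\mathcal R(w)$, Lemma 6.1 with $\kappa=w_a$ shows that $f_aR\in\mathcal R(w)$ if and only if
$$\varepsilon_a(R)+\langle\Lambda_w-\alpha(|R|),\alpha_a^\vee\rangle>0 .$$
Put $\Lambda=\Lambda_w-\alpha(|R_0|)$. Kashiwara's embedding $B(\Lambda)\to B(\infty)$ [Ka] preserves $\varepsilon_a$ and commutes with every nonzero $f_a$. Its image is therefore generated from the highest element by exactly the rule above. So the part of the copy that lies in $\mathcal R(w)$ is $B(\Lambda)$. ∎

## 7 Proof of Proposition 4.9

### 7.1 Preliminary steps

Put $h=N+k$. Arrange symbols $E_i$ and $U_a$ $(i,a\in\mathbb Z)$ in one row. Each family appears in increasing order, and $E_i$ precedes $U_a$ exactly when $\mu_i<a$. Number the positions so that $E_i$ stands at $i+\mu_i$ and $U_a$ stands at $a+\max\{i:\mu_i<a\}$.

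The pattern has period $h$, and there are $w_a$ symbols $E$ between $U_a$ and $U_{a+1}$. Give the gap between positions $j$ and $j+1$ the label $(i,a)$, where $E_i$ and $U_a$ are the last symbols of each kind before the gap. Then $\mu_i\le a\le\mu_{i+1}$.

Let $\gamma_j$ $(j\in\mathbb Z/h)$ be the simple roots of $\widehat{\mathfrak{sl}}_h$. To a pair of positions $j<j'$ attach $\gamma_{jj'}=\gamma_j+\dots+\gamma_{j'-1}$. Identify $\alpha_a$ with the root joining $U_a$ to $U_{a+1}$, and $\beta_i$ with the root joining $E_i$ to $E_{i+1}$.

In sums and products over pairs, pairs are taken modulo translation by $h$. They give each positive real root once and each $n\delta$ exactly $h$ times. Similarly, the $UU$ pairs give the positive roots of $\widehat{\mathfrak{sl}}_k$, with $n\delta$ occurring $k$ times. The $EE$ pairs give those of $\widehat{\mathfrak{sl}}_N$, with $n\delta$ occurring $N$ times.

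Let $\Delta_k$ and $\Delta_h$ denote the Weyl–Kac denominators $\prod_{\gamma>0}(1-e^{-\gamma})^{\mathrm{mult}\,\gamma}$ of $\widehat{\mathfrak{sl}}_k$ and $\widehat{\mathfrak{sl}}_h$.

### 7.2 A trace formula

**Lemma 7.1.** *The coefficient of $z^v$ in $\Delta_k\,r(w)/r(0)$ equals the coefficient of $e^{-\alpha(v)}$ in $\Delta_h\sum_\beta\widetilde\wp(\beta)e^{-\beta}$.*

*Proof.* We use plethystic notation for symmetric functions in an alphabet $Y$, with $\mathrm{Exp}(A)=\exp\sum_np_n[A]/n$. Put $t=q^{-1}$ and $X=Y/(q-1)$. Let $F_\xi=P_\xi[X;t]$ be the Hall–Littlewood functions. Define
$$(\mathsf UF)[Y]=\mathrm{Exp}\Big(\frac Y{q-1}\Big)F[Y+1],\qquad(\mathsf EF)[Y]=\mathrm{Exp}(-Y)\,F[Y+1-q].$$

We need two known facts about these operators.

First, the degree preserving part of $\mathsf E$ multiplies $F_\xi$ by $q^{\ell(\xi)}$. This is the eigenvalue equation for the Macdonald operator $D_0$ of [GHT], with one Macdonald parameter equal to $0$ and the other equal to $q$.

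Second, put $n(\xi)=\frac12(\langle\xi,\xi\rangle-|\xi|)$. Warnaar's identity [Wa, Theorem 1.1] states that
$$\sum_{\xi,\xi'}t^{n(\xi)+n(\xi')-\langle\xi,\xi'\rangle}P_\xi[X;t]P_{\xi'}[Z;t]=\mathrm{Exp}\big(X+Z+(t^{-1}-1)XZ\big).$$
Apply $\mathsf U$ to the Cauchy kernel $\sum_{\xi'}b_{\xi'}(t)F_{\xi'}P_{\xi'}[Z;t]=\mathrm{Exp}(tYZ)$. The result is the right side of Warnaar's identity with $Z$ replaced by $tZ$. Hence
$$\mathsf UF_{\xi'}=\sum_\xi\frac{t^{|\xi'|+n(\xi)+n(\xi')-\langle\xi,\xi'\rangle}}{b_{\xi'}(t)}F_\xi .$$

Let $O_j$ be $\mathsf U$ or $\mathsf E$, according to the symbol at position $j$. Let $s_j=e^{-\gamma_j}$, and let $\mathsf L$ be the degree operator. Consider the power series
$$\Omega=\mathrm{Tr}\big(O_1s_1^{\mathsf L}O_2s_2^{\mathsf L}\cdots O_hs_h^{\mathsf L}\big).$$
A monomial in the $s_j$ is a monomial in the $z_a=e^{-\alpha_a}$ exactly when its exponents agree on the two sides of each $E$. Selecting these monomials replaces each $\mathsf E$ by its degree preserving part. Computing the trace in the basis $F_\xi$ then gives (2.1). So the part of $\Omega$ consisting of monomials in the $z_a$ is $r(w)$.

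We now compute $\Omega$ in the power sum basis. Write $O_jF=\mathrm{Exp}(A_jY)F[Y+B_j]$. The operator under the trace sends $F$ to
$$\mathrm{Exp}\Big(\sum_{j=1}^hA_jY_j\Big)F[Y_{h+1}],\qquad\text{where } Y_1=Y,\quad Y_{j+1}=s_j(Y_j+B_j).$$
On polynomials in one variable $p$, the operator $F(p)\mapsto e^{Ap}F(sp+B)$ has trace
$$\sum_{n,i}\binom ni\frac{s^{n-i}(AB)^i}{i!}=\frac{e^{AB/(1-s)}}{1-s}.$$
The numerator is the value of $e^{Ap}$ at the fixed point of $p\mapsto sp+B$. Apply this to each power sum. The fixed point is given by $Y_{j'}=\sum_{j<j'}B_je^{-\gamma_{jj'}}$, so
$$\Omega=\prod_{n\ge1}(1-e^{-n\delta})^{-1}\ \mathrm{Exp}\Big(\sum_{j<j'}B_jA_{j'}\,e^{-\gamma_{jj'}}\Big).$$

The coefficient $B_jA_{j'}$ equals $1/(q-1)$ for a $UU$ pair, $-1$ for a mixed pair, and $q-1$ for an $EE$ pair. The same computation without any symbols $E$ shows that the prefactor and the $UU$ pairs together give $r(0)$. Therefore
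$$\frac{\Delta_k\,\Omega}{r(0)}=\Delta_k\prod_{\text{mixed}}(1-e^{-\gamma_{jj'}})\prod_{EE}\frac{1-e^{-\gamma_{jj'}}}{1-qe^{-\gamma_{jj'}}}=\Delta_h\sum_\beta\widetilde\wp(\beta)e^{-\beta}.$$
In the last step, the factor $1-e^{-n\delta}$ occurs $(k-1)+N=h-1$ times, as required.

Since $\Delta_k/r(0)$ is a series in the $z_a$, multiplication by it commutes with selecting the monomials in the $z_a$. The lemma follows. ∎

### 7.3 Extraction of the coefficient

The Weyl group of $\widehat{\mathfrak{sl}}_h$ consists of the bijections $\sigma:\mathbb Z\to\mathbb Z$ with $\sigma(j+h)=\sigma(j)+h$ and $\sum_{j=1}^h(\sigma(j)-j)=0$. The denominator identity [Kac] reads
$$\Delta_h=\sum_\sigma\mathrm{sgn}(\sigma)e^{-\gamma(\sigma)},$$
where $\gamma(\sigma)=\rho-\sigma^{-1}\rho$ is the sum of the $\gamma_{jj'}$ over the inversions of $\sigma$.

The coefficient $c_j(\sigma)$ of $\gamma_j$ in $\gamma(\sigma)$ is the number of inversions in $\mathbb Z^2$ that cross the gap after position $j$. If $r$ is the reflection exchanging the positions $j<j'$, then

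$$c_j(\sigma)-c_{j-1}(\sigma)=\sigma(j)-j,\qquad \gamma(\sigma r)=\gamma(\sigma)+\big(\sigma(j')-\sigma(j)\big)\gamma_{jj'}. \tag{7.1}$$

Arrange the symbols a second time, using $(\lambda_i)$ in place of $(\mu_i)$. Let $\sigma_0$ send the first position of each symbol to its second position. Since $\sum_{i=1}^N(\lambda_i-\mu_i)=0$, the displacements of the $E$'s in one period add up to zero, and so do those of the $U$'s. Thus $\sigma_0$ lies in the Weyl group. It has $\sum_{i=1}^N|\lambda_i-\mu_i|$ inversions modulo translation. This number is even, so $\mathrm{sgn}(\sigma_0)=1$.

The number of inversions of $\sigma_0$ across the gap labelled $(i,a)$ is
$$\sum_{j\le i}(\lambda_j-a)_++\sum_{j>i}(a-\lambda_j)_+ .$$
By (4.1), this equals $v_a-u_i$. Hence

$$\gamma(\sigma_0)=\alpha(v)-(\lambda-\mu). \tag{7.2}$$

From now on we identify each symbol with its first position. By (7.1) and (7.2), $\sigma_0$ moves $U_a$ by $v_a-v_{a-1}$. So
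$$w_a-(Cv)_a+1=\sigma_0(U_{a+1})-\sigma_0(U_a)>0,$$
and $\Lambda_w-\alpha(v)$ is dominant. The Weyl–Kac character formula and (2.2) then identify $\mathsf m(v,w)$ with the coefficient of $z^v$ in $\Delta_k\,r(w)/r(0)$. By Lemma 7.1,

$$\mathsf m(v,w)=\sum_\sigma\mathrm{sgn}(\sigma)\,\widetilde\wp\big(\alpha(v)-\gamma(\sigma)\big). \tag{7.3}$$

By (7.2), a term of (7.3) can be nonzero only if $\gamma(\sigma)-\gamma(\sigma_0)$ is a combination of the $\beta_i$. Such a combination has equal coefficients on the two sides of each $U$. By (7.1), $\sigma$ then agrees with $\sigma_0$ on all the $U_a$. So $\sigma=\sigma_0\tau$, where $\tau$ moves only the $E_i$. These $\tau$ form the group $W$, generated by the reflections $r_i$ exchanging $E_i$ and $E_{i+1}$.

For such $\sigma$, consider the weight $\omega(\sigma)=\mu+\rho+\big(\alpha(v)-\gamma(\sigma)\big)$ of $\widehat{\mathfrak{sl}}_N$. By (7.2), $\omega(\sigma_0)=\lambda+\rho$. Its pairing with $\beta_i^\vee$ is $\lambda_{i+1}-\lambda_i+1=\sigma_0(E_{i+1})-\sigma_0(E_i)$. Induction on the length of $\tau$, using (7.1), gives
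$$\langle\omega(\sigma),\beta_i^\vee\rangle=\sigma(E_{i+1})-\sigma(E_i),\qquad\omega(\sigma r_i)=r_i\,\omega(\sigma).$$
Hence $\omega(\sigma_0\tau)=\tau^{-1}(\lambda+\rho)$, and the right side of (7.3) is $\widetilde K_{\lambda\mu}(q)$. ∎

## 8 Comments on earlier work

(a) The operators $e_a$ and $f_a$ are due to Schilling [Sch]. Their mirror images were studied by Salisbury and Scrimshaw [SS2], who identified $*$ with Kashiwara's involution on $B(\infty)$. Lemma 6.1 is a one-box version of Sakamoto's commutation theorem [Sa]. On $B(\infty)$, with $\kappa=\eta_a$, it is the set of relations checked in [SS2]. The new ingredient is Proposition 4.7, which controls box removal for arbitrary riggings, where it is not injective.

(b) The covering argument of Section 5.4 is the folding technique of virtual crystals [OSS]. The contractibility test is analogous to Dhar's burning algorithm for sandpiles [Dh].

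(c) In type ADE, the first paragraph of the proof of Corollary 4.2 gives $\mathrm{RC}(0)=\{\varnothing\}$. So every highest weight rigged configuration is contractible, and Theorem 4.1 reduces to Lusztig's formula [Lu, KN].

(d) Proposition 4.9 is a graded form of I. Frenkel's level–rank duality [Fr]. It is predicted by the conjecture of Braverman and Finkelberg on Uhlenbeck spaces [BF], together with [Na2], and we do not claim the statement as new. The proof is included for completeness. Its trace computation follows the method of Carlsson, Nekrasov and Okounkov [CNO].

(e) Level–rank duality is special to type A. Theorem 4.1 holds for every quiver without loops, but our argument does not give the Kostka–Foulkes polynomials of the other affine types.

## References

[BF] Braverman A., Finkelberg M., Pursuing the double affine Grassmannian, I, *Duke Math. J.* **152** (2010), 175–206.

[CNO] Carlsson E., Nekrasov N., Okounkov A., Five dimensional gauge theories and vertex operators, *Mosc. Math. J.* **14** (2014), 39–61.

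[Dh] Dhar D., Self-organized critical state of sandpile automaton models, *Phys. Rev. Lett.* **64** (1990), 1613–1616.

[Fr] Frenkel I.B., Representations of affine Lie algebras, Hecke modular forms and Korteweg–de Vries type equations, *Lecture Notes in Math.* **933**, Springer, 1982, 71–110.

[GHT] Garsia A.M., Haiman M., Tesler G., Explicit plethystic formulas for Macdonald $q,t$-Kostka coefficients, *Sém. Lothar. Combin.* **42** (1999), B42m.

[HKOTY] Hatayama G., Kuniba A., Okado M., Takagi T., Yamada Y., Remarks on fermionic formula, arXiv:math/9812022.

[Ha] Hausel T., Kac's conjecture from Nakajima quiver varieties, *Invent. Math.* **181** (2010), 21–37, arXiv:0811.1569.

[Kac] Kac V.G., *Infinite-dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.

[Ka] Kashiwara M., On crystal bases of the $q$-analogue of universal enveloping algebras, *Duke Math. J.* **63** (1991), 465–516.

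[KR] Kirillov A.N., Reshetikhin N.Yu., The Bethe ansatz and the combinatorics of Young tableaux, *J. Soviet Math.* **41** (1988), 925–955.

[KN] Kodera R., Naoi K., Loewy series of Weyl modules and the Poincaré polynomials of quiver varieties, arXiv:1103.4207.

[Lu] Lusztig G., Fermionic form and Betti numbers, arXiv:math/0005010.

[Mo] Mozgovoy S., Fermionic forms and quiver varieties, arXiv:math/0610084.

[Na1] Nakajima H., Quiver varieties and Kac–Moody algebras, *Duke Math. J.* **91** (1998), 515–560.

[Na2] Nakajima H., Quiver varieties and branching, *SIGMA* **5** (2009), 003.

[OSS] Okado M., Schilling A., Shimozono M., Virtual crystals and Kleber's algorithm, *Comm. Math. Phys.* **238** (2003), 187–209.

[Sa] Sakamoto R., Rigged configurations and Kashiwara operators, *SIGMA* **10** (2014), 028.

[SS1] Salisbury B., Scrimshaw T., Rigged configurations for all symmetrizable types, arXiv:1509.07833.

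[SS2] Salisbury B., Scrimshaw T., Rigged configurations and the $*$-involution, arXiv:1601.06137.

[Sch] Schilling A., Crystal structure on rigged configurations, *Int. Math. Res. Not.* **2006**, Art. ID 97376, arXiv:math/0508107.

[Sl] Slofstra W., A Brylinski filtration for affine Kac–Moody algebras, *Adv. Math.* **229** (2012), 968–983.

[Vi] Viswanath S., Kostka–Foulkes polynomials for symmetrizable Kac–Moody algebras, *Sém. Lothar. Combin.* **58** (2008), B58f.

[Wa] Warnaar S.O., Hall–Littlewood functions and the $A_2$ Rogers–Ramanujan identities, *Adv. Math.* **200** (2006), 403–434.
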